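\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Schk}{\operatorname{Sch}_{k}}
\newcommand{\CK}{\operatorname{CK}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\OG}{\Omega^{\mathrm{Gor}}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\cExt}{\mathcal{E}xt}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
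\newcommand{\ch}{\tilde{c}_1}

\title{Algebraic Cobordism with Gorenstein Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the groups of Gorenstein cycles modulo flat deformation, on any scheme over any field. They satisfy descent for envelopes, localization and homotopy invariance with integer coefficients, and the proof uses no resolution of singularities. In characteristic zero they are the quotient of algebraic cobordism defined by Abel's formal group law. This determines which oriented homology theories have fundamental classes for Gorenstein schemes, and identifies the cobordism ring modulo conifold transitions.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a field and let $\Schk$ denote the separated $k$-schemes of finite type. The algebraic cobordism groups $\Omega_*(X)$ of Levine and Morel \cite{LM,LP} are generated by proper maps $Y\to X$ from smooth varieties. The target may be singular but the cycles may not, and this has two costs. First, the basic exact sequences are proved in characteristic zero. The descent sequence of Gonz\'alez and Karu \cite{GK}, for instance, rests on resolution of singularities and weak factorization. Second, a singular variety has in general no fundamental class in $\Omega_*$, as Levine showed in \cite{Levine}.

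It is natural to ask what happens when singular cycles are admitted. Local complete intersections, even derived ones, give nothing new in characteristic zero \cite{LM,LS}. At the other extreme, every scheme has a fundamental class in connective $K$-theory $\CK_*$ \cite{Cai,DL}. The Gorenstein condition lies in between. Hoyois, Jelisiejew, Nardin and Yakerson \cite{HJNY} showed that finite flat Gorenstein algebras with trivialized dualizing module give a model of hermitian $K$-theory. Here we compute the theory of all Gorenstein cycles, of any dimension and with any canonical bundle.

A \emph{Gorenstein cycle} of dimension $d$ on $X$ is a proper map $f:Y\to X$, where $Y$ is quasiprojective and Gorenstein of pure dimension $d$, possibly nonreduced. A \emph{deformation} is a proper map $W\to X\times U$, where $U\subset\Aa^1$ is an open set containing $0$ and $1$, and $W$ is quasiprojective and flat over $U$ with Gorenstein fibers of pure dimension $d$. Let $\OG_d(X)$ be the group completion of the monoid of Gorenstein cycles under disjoint union, modulo the relations
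\[ [W_0\to X]=[W_1\to X].\]
We impose no double point relation. These groups have proper push-forwards, smooth quasiprojective pull-backs and exterior products, all defined on cycles.

Let $R=\bigoplus_{d\ge0}R_d$ be the graded ring in which $R_d$ consists of the expressions $Q(t)\beta^d$, with $Q$ an integer-valued polynomial of degree at most $d$. Let $\Lambda\subset R$ be the graded subring defined by the symmetry of Serre duality,
\[ Q(1-t)=(-1)^dQ(t).\]
Put $B_*(X)=\CK_*(X)\otimes_{\ZZ[\beta]}R$. A line bundle $L$ has a formal power $L^t$ that acts on $B_*$ (see Section~\ref{sec-powers}), and we set
\[ \Phi[f:Y\to X]=f_*\big(\omega_Y^{\,t}\,[\cO_Y]\big)\in B_d(X).\]
For $X=\Spec k$ this is the Hilbert polynomial $\chi(Y,\omega_Y^t)\beta^d$.

\begin{theorem}\label{thm-main}
Let $k$ be any field. The map $\Phi$ identifies $\OG_*(\Spec k)$ with $\Lambda$, and for every $X$ in $\Schk$ it induces an isomorphism
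\[ \OG_*(X)\otimes_\Lambda R\ \cong\ \CK_*(X)\otimes_{\ZZ[\beta]}R.\]
\end{theorem}

The ring $R$ is free of rank two over $\Lambda$. Thus $\Phi$ is a complete invariant, and exact sequences pass from $\CK_*$ to $\OG_*$. Recall that an envelope is a proper map $\pi:\tilde X\to X$ such that each point of $X$ has a preimage with the same residue field.

\begin{corollary}\label{cor-descent}
Let $k$ be any field. For an envelope $\pi:\tilde X\to X$ and a closed subscheme $Z\subset X$, the sequences
\begin{gather*}
\OG_*(\tilde X\times_X\tilde X)\xrightarrow{p_{1*}-p_{2*}}\OG_*(\tilde X)\xrightarrow{\pi_*}\OG_*(X)\to0,\\
\OG_*(Z)\to\OG_*(X)\to\OG_*(X\smallsetminus Z)\to0
\end{gather*}
are exact, and $\OG_*(X)\cong\OG_{*+1}(X\times\Aa^1)$.
\end{corollary}

The first application is the comparison with algebraic cobordism. Let $u+v+\sum a_{ij}u^iv^j$ be the universal formal group law over the Lazard ring $\LL$. A formal group law is of \emph{Abel type} if $a_{ij}=0$ for all $i,j\ge2$.

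\begin{theorem}\label{thm-abel}
Let $k$ have characteristic zero. For every $X$ in $\Schk$, regarding smooth cycles as Gorenstein cycles gives an isomorphism
\[ \Omega_*(X)\otimes_\LL\LL/(a_{ij}: i,j\ge2)\ \cong\ \OG_*(X).\]
\end{theorem}

In particular, every Gorenstein scheme $Y$ that is quasiprojective is cobordant, as a cycle on $Y$ itself, to a difference of smooth cycles. The Abel law was studied by Buchstaber and Kholodov \cite{BK} and by Busato \cite{Busato}. To our recollection, the description of its coefficient ring by symmetric numerical polynomials is due to Clarke and Johnson. We reprove that description in Lemma~\ref{lem-abel} and claim no novelty for it.

The second application settles the Gorenstein case of the problem considered in \cite{Levine}. Let $A_*$ be an oriented Borel--Moore homology theory on quasiprojective schemes. By \emph{Gorenstein fundamental classes} we mean classes $[Y]_A\in A_d(Y)$, for all Gorenstein $Y$ of pure dimension $d$, such that $[\Spec k]_A=1$ and $f^*[Y]_A=[Y']_A$ for every l.c.i. morphism $f:Y'\to Y$ between such schemes.

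\begin{theorem}\label{thm-fund}
Let $k$ have characteristic zero, and suppose that restriction to open subschemes is surjective in $A_*$. Then $A_*$ has Gorenstein fundamental classes if and only if its formal group law is of Abel type. The classes are then unique.
\end{theorem}

The third application is an analogue of Totaro's theorem \cite{Totaro} that the Chern numbers invariant under flops are those of the elliptic genus. Let $Y_0$ be a projective variety whose singularities are \'etale locally $\{xy=zw\}\times\Aa^n$. We say that a smoothing $Y$ of $Y_0$ and a projective small resolution $Y'$ of $Y_0$ are related by a \emph{conifold transition}.

\begin{theorem}\label{thm-conifold}
Let $k$ have characteristic zero. The quotient of $\Omega_*(\Spec k)$ by the differences $[Y]-[Y']$ of conifold transitions is $\Lambda$. Hence a rational combination of Chern numbers is invariant under conifold transitions if and only if it is a combination of the numbers $\chi(Y,\omega_Y^m)$.
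\end{theorem}

In positive characteristic our results concern $\OG_*$ only. We do not prove descent there for the groups generated by smooth cycles.

\section{An Overview of Connective $K$-theory}

Let $\cM_d(X)$ be the category of coherent sheaves on $X$ with support of dimension at most $d$. Following Cai \cite{Cai}, let $\CK_d(X)$ be the image of $K_0(\cM_d(X))$ in $K_0(\cM_{d+1}(X))$. Quillen's localization theorem \cite{Quillen} gives exact sequences, compatible with proper push-forward,
\begin{gather}
0\to\CK_{d-1}(X)\to K_0(\cM_d(X))\to Z_d(X)\to0,\label{eq-cyc}\\
\bigoplus_{\dim V=d+1}k(V)^\times\to K_0(\cM_d(X))\to\CK_d(X)\to0.\label{eq-rat}
\end{gather}
Here $Z_d(X)$ is the group of $d$-cycles and $V$ runs over subvarieties. In (\ref{eq-rat}) a function algebraic over $k$ maps to zero. Any other function maps to $[\cO_{V'_0}]-[\cO_{V'_\infty}]$, where $V'\to X\times\PP^1$ is the normalization of its graph.

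We use the following properties from \cite{Cai}.
\begin{itemize}
\item The groups $\CK_*$ have proper push-forwards, flat pull-backs and exterior products. They satisfy localization and homotopy invariance.
\item $\CK_*(\Spec k)=\ZZ[\beta]$, where $\beta$ acts by the evident map $\CK_d\to\CK_{d+1}$, and $\CK_*/\beta=\CH_*$.
\item Every element of $\CK_*(X\times\PP^n)$ is uniquely a sum $\sum_{j\le n}x_j\times[\PP^j]$.
\item A line bundle $L$ has an operator $\ch(L):\CK_d\to\CK_{d-1}$, which sends $[\cF]$ to $[\cF]-[\cF\otimes L^{-1}]$. The formal group law is $z+w-\beta zw$.
\end{itemize}

\subsection{Descent}
The next lemma is a variant of a theorem of Gillet \cite{Gillet}.

\begin{lemma}\label{lem-descent}
For an envelope $\pi:\tilde X\to X$, the sequence
\[ \CK_*(\tilde X\times_X\tilde X)\xrightarrow{p_{1*}-p_{2*}}\CK_*(\tilde X)\to\CK_*(X)\to0\]
is exact.
\end{lemma}

\begin{proof}
First replace $\CK_d$ by the functor $\bigoplus_{\dim V=d}K_i(k(V))$, where $i=0$ or $1$. Choose for each $x\in X$ a preimage $s(x)$ with the same residue field. This gives a section $s$ of $\pi_*$. If $y\in\tilde X$ lies over $x$, the point $(y,s(x))$ of $\tilde X\times_X\tilde X$ has residue field $k(y)$. It shows that $a-s\pi_*a$ lies in the image of $p_{1*}-p_{2*}$ for $a\in K_i(k(y))$. So the sequence is exact for these functors. Its exactness is preserved by extensions and cokernels of functors, and we conclude from (\ref{eq-cyc}) and (\ref{eq-rat}) by induction on $d$.
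\end{proof}

\subsection{Powers of Line Bundles}\label{sec-powers}

The ring $R$ is free over $\ZZ[\beta]$ on the coefficients $b_i=\binom ti(-\beta)^i$ of the series $g(z)=(1-\beta z)^t$. This series satisfies
\begin{equation}\label{eq-char}
g(0)=1,\qquad g(z+w-\beta zw)=g(z)g(w).
\end{equation}
The identity expresses each $b_ib_j$ in the basis. Hence $R$ is the universal $\ZZ[\beta]$-algebra with a series satisfying (\ref{eq-char}).

The subring $\Lambda$ is the fixed ring of the involution $\sigma(t)=1-t$, $\sigma(\beta)=-\beta$. Put $\alpha=(1-t)\beta$, so that $\alpha-\sigma\alpha=\beta$. For $r\in R$, comparing leading coefficients shows that $r-\sigma r=\beta s$ with $s\in R$. Both $s$ and $r-\alpha s$ are invariant, and it follows that
\begin{equation}\label{eq-free}
R=\Lambda\oplus\Lambda\alpha.
\end{equation}

For a line bundle $L$ on $X$, define the operator $L^t=g(\ch(L^{-1}))$ on $B_*(X)$. It is multiplicative in $L$ and satisfies the projection formula. When $t$ is specialized to an integer $m$ it becomes tensor product with $L^m$. So for $Y$ projective of pure dimension $d$, the class $L^t[\cO_Y]$ pushes forward to $\chi(Y,L^t)\beta^d\in R$. The elements $\chi(\PP^j,\cO(t))\beta^j$ form a basis of $R$ over $\ZZ[\beta]$. We therefore have an isomorphism
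\[ \rho:\varinjlim_N\CK_*(X\times\PP^N)\longrightarrow B_*(X),\qquad \rho(x)=\pr_*\big(\cO(1)^t\,x\big),\]
and the transition maps on the left are injective. If $\gamma:X\to X\times\PP^N$ is the graph of a map that pulls $\cO(1)$ back to $L$, then
\begin{equation}\label{eq-graph}
\rho(\gamma_*x)=L^t\,x.
\end{equation}

Call a sequence $(x_m)_{m\ge0}$ in an abelian group \emph{polynomial} if one of its iterated differences vanishes. A polynomial sequence that is constant for large $m$ is constant. Since $L^t-1$ is locally nilpotent, the sequence $(L^m)^t\,x$ is polynomial for every $x\in B_*(X)$.

\subsection{The Class of a Gorenstein Cycle}

\begin{lemma}\label{lem-phi}
The formula for $\Phi$ defines a homomorphism $\OG_d(X)\to B_d(X)$.
\end{lemma}

\begin{proof}
Let $W\to X\times U$ be a deformation and let $A$ be very ample on $W$. We show that the classes $(\omega_{W/U}\otimes A^m)^t[\cO_{W_i}]$, $i=0,1$, have the same image in $B_d(X)$. These images are polynomial in $m$, so we may take $m$ large. Then $\omega_{W/U}\otimes A^m$ defines a map $W\to\PP^N$, and it suffices to compare the images of $[\cO_{W_i}]$ in $\CK_d(X\times\PP^N)$.

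Let $T$ be the scheme-theoretic image of $W$ in $X\times\PP^N$. It has dimension at most $d+1$. By flatness of $W\to U$, the two classes in $G_0(T)$ are the restrictions to $0$ and $1$ of a single class in $G_0(T\times U)$. They agree because $G_0(T)\to G_0(T\times U)$ is surjective.
\end{proof}

The map $\Phi$ commutes with proper push-forwards, restriction to open sets and exterior products.

\section{Proof of the main theorem}

The geometric content of Theorem~\ref{thm-main} is in the following statement.

\begin{proposition}\label{prop-main}
Let $X\in\Schk$ and $d\ge0$.
\begin{enumerate}[(a)]
\item There is a homomorphism $\delta:B_{d+1}(X)\to\OG_d(X)$ such that
\[ \delta\, f_*\big(\omega_W(D)^t\,[\cO_W]\big)=[D\to X]\]
for every Gorenstein cycle $f:W\to X$ of dimension $d+1$ and every effective Cartier divisor $D\subset W$, possibly empty.
\item The map $\OG_d(X)\to\CH_d(X)$ sending $[f:Y\to X]$ to $f_*[Y]$ is surjective.
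\item $\Phi$ maps $\OG_d(\Spec k)$ onto $\Lambda_d$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-main} and Corollary~\ref{cor-descent}]
Assume the proposition. Apply (a) first with $D$ empty, and then with $W=Y\times\PP^1$ and $D=Y\times\{0\}$. Since $\chi(\PP^1,\cO(-t))\beta=\alpha$, we get
\[ \delta(\Phi y)=0,\qquad\delta(\alpha\,\Phi y')=y'\]
for $y\in\OG_{d+1}(X)$ and $y'\in\OG_d(X)$. So $\Phi$ is injective, and (c) identifies the coefficient ring with $\Lambda$. If $\Phi y+\alpha\Phi y'=0$, then applying $\delta$ gives $y'=0$, and hence $y=0$. By (\ref{eq-free}), the map $\OG_*(X)\otimes_\Lambda R\to B_*(X)$ is injective.

The $R$-module $B_*(X)$ is nonnegatively graded, and its quotient by the elements of $R$ of positive degree is $\CH_*(X)$. Surjectivity thus follows from (b). The corollary follows from (\ref{eq-free}) and the corresponding properties of $\CK_*$.
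\end{proof}

A class in $B_{d+1}(X)$ is represented by arbitrary coherent sheaves, and $\delta$ must turn these into Gorenstein schemes. We do this in three steps.
\begin{enumerate}
\item A symmetric form on a Cohen--Macaulay sheaf of dimension $d$ gives a class in $\OG_d(X)$.
\item A sheaf of dimension $d+1$ with a form at its generic points has a discriminant form of dimension $d$. After a correction, the class of the discriminant depends only on the class of the sheaf in connective $K$-theory.
\item Step (2) is carried out on Gorenstein schemes over $X$, and it descends to $X$ along a Gorenstein envelope.
\end{enumerate}
The algebra $\cO_Z\oplus M\oplus E$ of step (1), and its use for turning forms into schemes, come from \cite{HJNY}, where the modules are locally free. Discriminant forms are a classical tool in the theory of lattices. The map $\delta$ is modeled on Karoubi's boundary map from $K$-theory to hermitian $K$-theory.

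\subsection{Gorenstein Schemes from Symmetric Forms}

Let $Z$ be quasiprojective, Cohen--Macaulay of pure dimension $d$, and proper over $X$. Fix a line bundle $L$ on $Z$ and put $E=\omega_Z\otimes L^{-1}$. All sheaves in this subsection are maximal Cohen--Macaulay (MCM). On them $M^*=\cHom(M,E)$ is an exact duality. A \emph{form} is a sheaf $M$ with a symmetric pairing $\varphi:M\otimes M\to E$ that induces $M\cong M^*$. We write $H(M)=M\oplus M^*$ for the hyperbolic form.

Given a form, let
\[ Z[M]=\Spec_Z(\cO_Z\oplus M\oplus E),\]
where $M$ multiplies into $E$ by $\varphi$, and $E$ annihilates $M\oplus E$. Multiplication followed by projection to $E$ is the form $M\perp H(\cO_Z)$. By finite duality, $Z[M]$ is Gorenstein and its canonical bundle is the pull-back of $L$. Define
\[ \theta(M)=\big[Z[M]\to X\big]-\big[Z[0]\to X\big]\in\OG_d(X).\]
For any MCM sheaf $M$, put $h(M)=\theta(H(M))$.

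A \emph{sublagrangian} of a form $M$ is a subsheaf $I\subset I^\perp$ with $M/I$ MCM. Then $I^\perp/I$ is a form. For a coordinate $s$ on $\Aa^1$, the sheaf
\begin{equation}\label{eq-rees}
s^{-1}I[s]+I^\perp[s]+sM[s]\ \subset\ M[s,s^{-1}]
\end{equation}
is a flat family of forms. Its fiber at $1$ is $M$, and its fiber at $0$ is $I^\perp/I\perp H(I)$.

\begin{lemma}\label{lem-theta}
\begin{enumerate}[(a)]
\item Let $Y\to Z$ be finite, with $Y$ Gorenstein of pure dimension $d$. Let $\tau:\cO_Y\to E$ be the trace given by an isomorphism $\omega_Y\cong L|_Y$, and give $\cO_Y$ the form $\tau(ab)$. Then $\theta(\cO_Y)=[Y\to X]$.
\item $\theta$ is additive for orthogonal sums, and $\theta(M)=\theta(I^\perp/I)+h(I)$ for a sublagrangian $I$.
\item $h$ is additive for exact sequences, and $h(M)=2\theta(M)$ if $M$ is a form.
\item $\theta$ and $h$ commute with push-forward along finite maps $Z'\to Z$, where $Z'$ is Cohen--Macaulay of pure dimension $d$ and carries the pull-back of $L$.
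\end{enumerate}
\end{lemma}

\begin{proof}
(a) On $(\cO_Z\oplus\cO_Y\oplus E)[s]$, define the product of $a,b\in\cO_Y$ to be $s\,ab+\tau(ab)$, and let $E$ annihilate $\cO_Y\oplus E$. This is associative, since a triple product equals $s^2abc+s\,\tau(abc)$. Multiplication followed by projection to $E$ is independent of $s$, so all fibers are Gorenstein. The fiber at $0$ is $Z[\cO_Y]$. At $s=1$, the map $a\mapsto a+\tau(a)$ is a multiplicative isomorphism of $\cO_Y$ onto an ideal with quotient $\cO_Z\oplus E$. This ideal has a unit element, so the fiber is $Y\sqcup Z[0]$.

(b) Let $e$ be the class of $Z[0]$. Part (a), applied to $Z[M]$ and to $Z[M]\sqcup Z[N]$, gives
\begin{align*}
\theta(M\perp H(\cO_Z))&=\theta(M)+e,\\
\theta(M\perp N\perp H(\cO_Z)\perp H(\cO_Z))&=\theta(M)+\theta(N)+2e.
\end{align*}
Additivity follows. For the second assertion, apply the construction $Z[-]$ to the family (\ref{eq-rees}).

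(c) If $0\to M'\to M\to M''\to0$ is exact, then $I=M'\oplus M''^*$ is a sublagrangian of $H(M)$ with $I=I^\perp$. So $h(M)=h(M')+h(M'')$. Likewise, the diagonal of $(M,\varphi)\perp(M,-\varphi)$ gives $h(M)=\theta(M,\varphi)+\theta(M,-\varphi)$. The two terms are equal, because the two algebras are isomorphic by a sign change on $E$.

(d) By (a), the class of $Z'[M]$ equals $\theta(M\perp H(\cO_{Z'}))$ computed on $Z$. Subtract the case $M=0$.
\end{proof}

\subsection{Ambient Schemes}

Fix $d$. An \emph{ambient scheme} is a quasiprojective Gorenstein scheme $P$, proper over $X$, whose components have dimension at least $d+1$.

Every $X$ has an ambient envelope. Indeed, every quasiprojective variety has a projective birational Cohen--Macaulay model \cite{Kawasaki,Cesnavicius}. By Chow's lemma and noetherian induction, $X$ has an envelope that is a disjoint union of quasiprojective Cohen--Macaulay varieties $Z$. Replace each $Z$ by $Z[0]\times\PP^{d+1}$.

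Fix an ambient scheme $P$ and a line bundle $L$ on it. In order to treat families at the same time, let $S$ be either $\Spec k$ or the semilocalization of $\Aa^1$ at $0$ and $1$. Let $n$ be $d$ or $d+1$, and let $\cM_n(P_S)$ consist of the coherent sheaves on $P\times S$ whose support has fibers of dimension at most $n$ over $S$.

Finitely many such sheaves are always modules over one \emph{complete intersection} $Z\subset P\times S$, flat over $S$ with Gorenstein fibers of pure dimension $n$. To find $Z$, cut each connected component of $P\times S$ repeatedly by sections of high twists of the annihilator ideal. By prime avoidance, each section can be chosen nonzero at the generic points of all fibers of the previous intersection.

Let $\cC_n(P_S)\subset\cM_n(P_S)$ consist of the sheaves that are MCM on such a $Z$. Equivalently, they are flat over $S$ with Cohen--Macaulay fibers of pure dimension $n$. Every coherent sheaf on $Z$ has a finite resolution by MCM sheaves, so
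\[ K_0(\cC_n(P_S))=K_0(\cM_n(P_S)).\]
The duality $M^*=\cHom(M,E)$ on $\cC_n(P_S)$, where $E=\omega_{Z/S}\otimes L^{-1}$, does not depend on $Z$. It commutes with restriction to fibers and with finite push-forward.

By Lemma~\ref{lem-theta}(d), the classes $\theta$ and $h$ are defined on $\cC_d(P)$ independently of $Z$. If $T$ is a form in $\cC_d(P_S)$ with $S$ semilocal, then $Z[T]$ and $Z[0]$ spread out to deformations over an open subset of $\Aa^1$. Hence
\begin{equation}\label{eq-hom}
\theta(T_0)=\theta(T_1),\qquad h(y_0)=h(y_1)\ \text{ for }y\in K_0(\cM_d(P_S)),
\end{equation}
where the $y_i$ are the derived restrictions. By (\ref{eq-rat}), after a change of coordinate on $\PP^1$, we see that $h$ induces a homomorphism
\[ h:\CK_d(P)\to\OG_d(X).\]

\subsection{Lattices and Discriminants}

Let $Z\subset P\times S$ be a complete intersection with fibers of dimension $n$. Let $\cO_\gen$ be its semilocal ring at the generic points of all its fibers. This ring is Gorenstein of dimension at most one. For a coherent sheaf $\cF$ on $Z$, write $\cF_\gen=\cF\otimes\cO_\gen$. It vanishes exactly when the support of $\cF$ has fibers of dimension less than $n$.

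A \emph{generic form} is a finite $S$-flat $\cO_\gen$-module with a perfect symmetric pairing into $E_\gen$. A generic form on $\cF$ is one on $\cF_\gen$. Since $E_\gen$ is free, $\cO_Z$ has a generic form. If $S=\Spec k$ and $V$ is a reduced component of $Z$, then $\cO_V$ has one too, with values in the socle of $E_\gen$.

\begin{lemma}\label{lem-lattice}
If $\cF_\gen$ is flat over $S$, then there is an MCM sheaf $M$ on $Z$ with $M_\gen\cong\cF_\gen\oplus\cO_\gen^r$ for some $r$.
\end{lemma}

\begin{proof}
We take syzygies in resolutions by vector bundles of constant rank, and write $N^\vee=\cHom(N,\cO_Z)$. Fix $l>\dim Z$. Let $N$ be an $l$-th syzygy of $\cF$, and let $N'$ be an $l$-th syzygy of $N^\vee$. Both are MCM. The module $\cF_\gen$ is MCM, so dualizing the first resolution exhibits $\cF_\gen^\vee$ as an $l$-th syzygy of $N_\gen^\vee$. Schanuel's lemma gives $N'_\gen\oplus\cO_\gen^a\cong\cF_\gen^\vee\oplus\cO_\gen^r$ for some $a$ and $r$. Take $M=N'^\vee\oplus\cO_Z^a$.
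\end{proof}

In particular, for every $n$-dimensional subvariety $V\subset P$, there is a sheaf in $\cC_n(P)$ that has a generic form and whose cycle is $[V]+r[Z]$.

Now let $n=d+1$, and let $M$ be MCM on $Z$ with a generic form $\varphi$. A \emph{lattice} is a coherent MCM subsheaf $M'\subset M_\gen$ with $M'_\gen=M_\gen$. The form identifies $M'^*$ with a lattice, and we call $M'$ \emph{integral} if $M'\subset M'^*$. For a suitable effective Cartier divisor $C\subset Z$ missing the generic points of the fibers, $M(-C)$ is integral and lies in any given finite set of lattices.

An inclusion of lattices is injective on each fiber. Its cokernel is therefore flat, and lies in $\cC_d(P_S)$ by the depth lemma. If $M'$ is integral, then $\varphi$ induces a symmetric pairing on $T=M'^*/M'$ with values in $E_\gen/E$. We have
\[ \cHom(T,E_\gen/E)=\cExt^1_Z(T,E)=T^*,\]
and dualizing $0\to M'\to M'^*\to T\to0$ shows that the pairing is perfect. So $T$ is a form in $\cC_d(P_S)$, the \emph{discriminant} of $M'$.

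For $S=\Spec k$, choose an integral lattice $M'\subset M$ and define
\[ \mu(M)=h(M/M')-\theta(M'^*/M')\in\OG_d(X).\]
This does not depend on $M'$. Indeed, if $M''\subset M'$ is a smaller lattice, then $M'/M''$ is a sublagrangian of $M''^*/M''$ with orthogonal $M'^*/M''$. By Lemma~\ref{lem-theta}, both terms increase by $h(M'/M'')$.

The class $\mu$ is additive for orthogonal sums. It is independent of $Z$ and commutes with finite push-forward, because lattices, duals and discriminants do. When $S$ is semilocal, an integral lattice over $S$ restricts to integral lattices on the fibers. So (\ref{eq-hom}) gives
\begin{equation}\label{eq-mu}
\mu(M_0)=\mu(M_1).
\end{equation}

\subsection{The Boundary Map on an Ambient Scheme}

\begin{lemma}\label{lem-cycle}
Let $M,N\in\cC_{d+1}(P)$ have generic forms and the same cycle, so that $[M]-[N]\in\CK_d(P)$ by (\ref{eq-cyc}). Then
\[ \mu(M)-\mu(N)=h([M]-[N]).\]
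\end{lemma}

\begin{proof}
Let $\epsilon(M,N)$ be the difference of the two sides. It is additive along chains of sheaves with the same cycle, and does not change when the same summand is added to $M$ and $N$. It vanishes when the generic forms are isometric, as one sees by using a common integral lattice.

Fix a complete intersection $Z\subset P$ carrying $M$ and $N$, and let $S$ be semilocal. We claim that $M_\gen$ and $N_\gen$ are joined by a chain of generic forms on $Z\times S$. We may work at one generic point of $Z$, with maximal ideal $\mathfrak m$. Suppose that a form $G$ there is not semisimple, and let $l\ge1$ be maximal with $I=\mathfrak m^lG\ne0$. Then $I$ is semisimple and $I\subset I^\perp$. The family (\ref{eq-rees}) joins $G$ to $I^\perp/I\perp H(I)$. By induction on length, $G$ is joined to a semisimple form. Semisimple modules of the same length are isomorphic, and two forms $\varphi_0,\varphi_1$ on one module are joined by $(1-s)\varphi_0+s\varphi_1$. This proves the claim.

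Add to every member of the chain the same constant free form, of large rank $r$. By Lemma~\ref{lem-lattice}, each member then comes from an MCM sheaf $K$ on $Z\times S$. We have $\mu(K_0)=\mu(K_1)$ by (\ref{eq-mu}). Also $[K_0]=[K_1]$ in $G_0(Z)$, because $G_0(Z)\to G_0(Z\times S)$ is surjective. So $\epsilon(K_0,K_1)=0$. Summing along the chain gives $\epsilon(M\oplus\cO_Z^r,N\oplus\cO_Z^r)=0$.
\end{proof}

By (\ref{eq-cyc}) and the remark after Lemma~\ref{lem-lattice}, every $x\in K_0(\cM_{d+1}(P))$ can be written as $[M]-[N]+y$. Here $M,N\in\cC_{d+1}(P)$ have generic forms and $y\in\CK_d(P)$. By Lemma~\ref{lem-cycle}, the formula
\[ \delta_{P,L}(x)=\mu(M)-\mu(N)+h(y)\]
gives a well-defined homomorphism. For a finite map $q:P'\to P$ of ambient schemes over $X$, we have
\begin{equation}\label{eq-finite}
\delta_{P,L}\circ q_*=\delta_{P',q^*L}.
\end{equation}

\begin{lemma}\label{lem-rat}
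The map $\delta_{P,L}$ factors through $\CK_{d+1}(P)$.
\end{lemma}

\begin{proof}
Let $V'$ be a normal variety of dimension $d+2$, finite over $P\times\PP^1$ and dominating $\PP^1$. Let $\cF$ be the direct image of $\cO_{V'}$, restricted to $P\times S$ with $S$ semilocal. By (\ref{eq-rat}), we must show that $\delta_{P,L}[\cF_0]=\delta_{P,L}[\cF_1]$.

Choose a complete intersection $Z\subset P\times S$ carrying $\cF$. Then $\cF_\gen$ is a semilocal Dedekind domain or a field, and is flat over $S$. Its canonical module $\operatorname{Hom}(\cF_\gen,E_\gen)$ is thus free of rank one, and a generator $\tau$ gives a generic form $\tau(ab)$. Take $M$ as in Lemma~\ref{lem-lattice}. Both $M$ and $\cO_Z$ have generic forms.

The sheaves $M$ and $\cF\oplus\cO_Z^r$ become isomorphic over $\cO_\gen$. So $[\cF]-[M]+r[\cO_Z]$ is the image of a class $y\in K_0(\cM_d(P_S))$. Restricting to the fibers, we find
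\[ \delta_{P,L}[\cF_i]=\mu(M_i)-r\mu(\cO_{Z_i})+h(y_i),\qquad i=0,1.\]
By (\ref{eq-hom}) and (\ref{eq-mu}), the right side is independent of $i$.
\end{proof}

\subsection{Change of Line Bundle and of Ambient Scheme}

By (\ref{eq-finite}), the maps $\delta_{P\times\PP^N,\cO(1)}$ are compatible as $N$ grows. Through $\rho$ they define
\[ \delta_P:B_{d+1}(P)\to\OG_d(X),\]
and the maps $\delta_P$ commute with finite push-forward.

\begin{lemma}\label{lem-change}
\begin{enumerate}[(a)]
\item $\delta_P(L^t\,x)=\delta_{P,L}(x)$ for all $L$ and all $x\in\CK_{d+1}(P)$.
\item $\delta_P\circ q_*=\delta_{P'}$ for every map $q:P'\to P$ of ambient schemes over $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For globally generated $L$ this follows from (\ref{eq-graph}) and (\ref{eq-finite}). In general, let $A$ be very ample with generating sections $a_0,\dots,a_N$. For $m\ge0$, let $\gamma_m:P\to P\times\PP^N$ be the graph of $(a_0^m:\dots:a_N^m)$. The sequence $\gamma_{m*}x$ is polynomial by (\ref{eq-graph}). Hence so is
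\[ \delta_{P,L\otimes A^m}(x)=\delta_{P\times\PP^N,L\boxtimes\cO(1)}(\gamma_{m*}x).\]
This agrees with the polynomial sequence $\delta_P((L\otimes A^m)^t\,x)$ for large $m$, and therefore for $m=0$.

(b) The map $q$ is projective, so it suffices to treat the projection $P\times\PP^n\to P$. The group $B_{d+1}(P\times\PP^n)$ is spanned by the classes $x\times[\PP^j]$, which push forward to $\beta^jx$. Let $\phi_m:\PP^j\to\PP^j\subset\PP^n$ raise the coordinates to the $m$-th power, so that $\phi_0$ is constant. The sequence $\phi_{m*}[\PP^j]\in\CK_j(\PP^n)$ is polynomial by (\ref{eq-graph}). For $m\ge1$ the map $\phi_m$ is finite, and so
\[ \delta_{P\times\PP^n}\big(x\times\phi_{m*}[\PP^j]\big)=\delta_{P\times\PP^j}\big(x\times[\PP^j]\big).\]
The left side is thus constant for all $m\ge0$. Its value at $1$ is $\delta_{P\times\PP^n}(x\times[\PP^j])$, and its value at $0$ is $\delta_P(\beta^jx)$.
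\end{proof}

\subsection{Completion of the Proof of Proposition~\ref{prop-main}}

(a) Choose ambient envelopes $P\to X$ and $P_1\to P\times_XP$. By Lemma~\ref{lem-change}(b), the two push-forwards $B_{d+1}(P_1)\to B_{d+1}(P)$ become equal after applying $\delta_P$. By Lemma~\ref{lem-descent}, tensored with $R$, the map $\delta_P$ descends to a map $\delta$ on $B_{d+1}(X)$. If $f:P'\to X$ is any ambient scheme, then the envelope $P\sqcup P'$ defines the same $\delta$, because $B_*(P)\to B_*(X)$ is surjective. So $\delta\circ f_*=\delta_{P'}$.

Now take $P'=W$ and $L=\omega_W(D)$. With $Z=W$ we have $E=\cO_W(-D)$, and multiplication is a generic form on $\cO_W$. The lattice $\cO_W(-D)$ is integral, with dual $\cO_W$. Its discriminant is $\cO_D$, with a form of the kind considered in Lemma~\ref{lem-theta}(a). By Lemma~\ref{lem-change}(a) and Lemma~\ref{lem-theta}(c),
\[ \delta f_*\big(L^t[\cO_W]\big)=\mu(\cO_W)=h(\cO_D)-\theta(\cO_D)=\theta(\cO_D)=[D\to X].\]

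(b) The map in question is $\Phi$ followed by $B_*\to\CH_*$. It takes $\theta(T)$ to the cycle of $T$ and $h(T)$ to twice that cycle, pushed forward to $X$. Let $P$ be an ambient envelope. By the remark after Lemma~\ref{lem-lattice}, it suffices to reach the cycle of a sheaf $M\in\cC_d(P)$ that has a generic form.

On $P\times\PP^1$, with the line bundle $\cO\boxtimes\cO(-1)$, the sheaf $N=M\boxtimes\cO$ has a generic form, and $N^*=M^*\boxtimes\cO(-1)$. For an integral lattice $N'\subset N$, the sheaves $N/N'$ and $N'^*/N^*$ are dual, so they have the same cycle. Hence the cycle of $\mu(N)$ is the image of the cycle of $[N]-[N^*]\in\CK_d(P\times\PP^1)$. This last class pushes forward to $[M]$ on $P$.

(c) The image lies in $\Lambda_d$ by Serre duality. The elements $Q_i=\chi(\PP^d,\cO(t-i))\beta^d$, for $1\le i\le d+1$, form a basis of $R_d$, and $\sigma Q_i=Q_{d+2-i}$. So the orbit sums span $\Lambda_d$. Take $Z=\PP^d$ and $L=\cO(1)$. Then $E=\cO(-d-2)$ and $\Phi\theta(M)=\chi(M(t))\beta^d$. The orbit sums are realized by the forms $H(\cO(-i))$ and, when $d$ is even, $\cO(-d/2-1)$. \qed

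\begin{remark}
A simpler version of the argument shows that Cohen--Macaulay cycles modulo flat deformation give $\CK_*(X)$ itself. Let $h(M)$ be the class of the square-zero extension $\Spec(\cO_Z\oplus M)$ minus the class of $Z$. The proof of Lemma~\ref{lem-theta}, with $E$ deleted, shows that $h(\cO_Y)=[Y\to X]$, and that $h$ respects direct sums and finite push-forward. Extensions degenerate to direct sums, so $h$ is defined on $\CK_d(P)$. As in Lemma~\ref{lem-change}(b) and part (a) above, it descends to $\CK_d(X)$. There it is inverse to $[f:Y\to X]\mapsto f_*[\cO_Y]$.
\end{remark}

\section{Proofs of the applications}

In this section $k$ has characteristic zero.

\subsection{The Abel Formal Group Law}

Let $F$ be the formal group law over $R$ obtained from $z+w-\beta zw$ by the change of coordinate $u=z/g(z)$.

\begin{lemma}\label{lem-abel}
The kernel of the map $\LL\to R$ classifying $F$ is generated by the $a_{ij}$ with $i,j\ge2$.
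\end{lemma}

\begin{proof}
Put $u=z/g(z)$ and $v=w/g(w)$. By (\ref{eq-char}),
\[ F(u,v)=\frac{z+w(1-\beta z)}{g(z)g(w)}=\frac u{g(w)}+v\,\frac{1-\beta z}{g(z)}.\]
So $F$ is of Abel type.

Conversely, let $G$ be the universal law over $C=\LL/(a_{ij}:i,j\ge2)$. Embed $C$ in $C'=C[a]/(a^2-a_{11}a-2a_{12})$, and put
\[ \beta=2a-a_{11},\qquad p(u)=1+au+\sum_{i\ge2}a_{1i}u^i,\qquad q(u)=p(u)-\beta u.\]
Then $G(u,v)=u\,p(v)+v\,q(u)$, and associativity reads
\[ u\big(p(G(v,w))-p(v)p(w)\big)=w\big(q(G(u,v))-q(u)q(v)\big).\]
The symmetric series $p(G(v,w))-p(v)p(w)$ is thus homogeneous linear in $w$, so it is a constant times $vw$. The constant is $a\,a_{11}+2a_{12}-a^2=0$. Hence $p(G(u,v))=p(u)p(v)$.

It follows that the coordinate $z=u/p(u)$ turns $G$ into $z+w-\beta zw$, and that $1/p(u)$, as a series in $z$, satisfies (\ref{eq-char}). The universal property of $R$ gives a map $R\to C'$ carrying $F$ to $G$. So the kernel of $\LL\to R$ maps to zero in $C$.
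\end{proof}

\subsection{Comparison with Algebraic Cobordism}

\begin{proof}[Proof of Theorem~\ref{thm-abel}]
We begin with quasiprojective schemes. Dai and Levine \cite{DL} prove that $\Omega_*\otimes_\LL\ZZ[\beta]\cong\CK_*$, and that the classes $[\cO_Y]$ are compatible with l.c.i. pull-back. As $\Omega_*$ is the universal oriented Borel--Moore homology theory \cite{LM}, the theory $B_*$ is universal among the $R$-linear ones with law $z+w-\beta zw$.

Twist $B_*$ by the multiplicative class $N\mapsto(\det N)^t$, as in \cite[\S\S4.1.9, 7.4.2]{LM}. The twisted theory $B'_*$ has the same groups and push-forwards. Its pull-back along $f$ is $(\det N_f)^t\circ f^*$, where $N_f$ is the virtual normal bundle, and its formal group law is $F$. The class of a smooth $Y$ in $B'_*(Y)$ is $\omega_Y^t[\cO_Y]$. So the classifying map $\Omega_*\to B'_*$ is given on cycles by $\Phi$. Twisting is invertible, so $B'_*$ is universal among the $R$-linear theories with law $F$. That is,
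\begin{equation}\label{eq-twist}
\Omega_*(X)\otimes_\LL R\cong B'_*(X),
\end{equation}
where $\LL\to R$ classifies $F$.

Since $\Phi$ is injective, the double point relations of \cite{LP} hold in $\OG_*(X)$. This remains true for any $X$ in $\Schk$, because each relation is pushed forward from its quasiprojective total space. We obtain natural maps
\[ \psi:\Omega_*(X)\otimes_\LL\Lambda\to\OG_*(X).\]
For quasiprojective $X$, the map $\psi\otimes_\Lambda R$ is an isomorphism by (\ref{eq-twist}) and Theorem~\ref{thm-main}. So $\psi$ is one too, by (\ref{eq-free}). In general, choose a projective envelope $\tilde X\to X$ with $\tilde X$ quasiprojective. Then $\tilde X\times_X\tilde X$ is quasiprojective. The descent sequence is exact for $\Omega_*$ by \cite[Theorem~1.1]{GK}, and for $\OG_*$ by Corollary~\ref{cor-descent}. Hence $\psi$ is an isomorphism for all $X$.

By Lemma~\ref{lem-abel}, it remains to show that $\LL\to\Lambda$ is onto. We show that the classes $\theta(M)$ in the proof of Proposition~\ref{prop-main}(c) are combinations of smooth ones. The scheme $\PP^d[0]$ is defined by $x^2=0$ in the total space of $\cO(d+2)$. The scheme $\PP^d[H(\cO(-i))]$ is defined by $x^2=y^2=0$ in the total space of $\cO(i)\oplus\cO(d+2-i)$. The scheme $\PP^d[\cO(-d/2-1)]$ is defined by $x^3=0$ in the total space of $\cO(d/2+1)$. Replacing the zeros by general forms of the appropriate degrees deforms each of them to a smooth cover of $\PP^d$.
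\end{proof}

\subsection{Fundamental Classes}

\begin{proof}[Proof of Theorem~\ref{thm-fund}]
For an l.c.i. morphism $f:Y'\to Y$ of Gorenstein schemes, we have $\omega_{Y'}=f^*\omega_Y\otimes\det N_f$. So the elements $\omega_Y^t[\cO_Y]=\Phi[Y\to Y]$ are Gorenstein fundamental classes in $B'_*$. They lie in the subtheory $\Omega_*\otimes_\LL\Lambda$. If the law of $A_*$ is of Abel type, then this subtheory maps to $A_*$, and existence follows.

Conversely, suppose that classes $[Y]_A$ are given. They are additive for disjoint unions, by restriction to open sets. Let $f:W\to X\times U$ be a deformation. By flatness and base change, the pull-back of $f_*[W]_A$ to $X\times\{i\}$ is the image of $[W_i]_A$. The pull-backs to $0$ and $1$ agree, because $A_*(X)\to A_{*+1}(X\times U)$ is surjective. We therefore get a map $\OG_*\to A_*$ that extends the classifying map $\Omega_*\to A_*$. By Theorem~\ref{thm-abel}, the law of $A_*$ is of Abel type. Since $\Omega_*(Y)\to\OG_*(Y)$ is onto, the image $[Y]_A$ of $[Y\to Y]$ is uniquely determined.
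\end{proof}

\subsection{Conifold Transitions}

\begin{proof}[Proof of Theorem~\ref{thm-conifold}]
The differences $[Y]-[Y']$ span an ideal $J\subset\LL$. The small resolution $\pi:Y'\to Y_0$ is crepant, and $R\pi_*\cO_{Y'}=\cO_{Y_0}$. So $Y'$, $Y_0$ and $Y$ have the same Hilbert polynomial, and $J$ maps to zero in $\Lambda$. By Theorem~\ref{thm-abel}, it remains to show that $a_{ij}\in J$ for $i,j\ge2$.

Let $L$ and $L'$ be very ample on $M=\PP^i\times\PP^j$. Let $Y'\subset M\times\PP^1$ be the intersection of general divisors of $L\boxtimes\cO(1)$ and $L'\boxtimes\cO(1)$. Its image $Y_0\subset M$ is cut out by the determinant of a general $2\times2$ matrix. By Bertini's theorem, $Y_0$ has singularities of the required type and $Y'$ is a small resolution. A general divisor $Y$ of $L\otimes L'$ is a smoothing.

Put $u=\ch(L)$, $v=\ch(L')$ and $e(u)=1+\sum_{l\ge1}a_{l1}u^l$. Let $\xi$ be the class of a point on $\PP^1$. Since $\xi^2=0$, the class of $Y'$ on $M\times\PP^1$ is $(u+\xi e(u))(v+\xi e(v))$. Using $[\PP^1]=-a_{11}$, we find in $\Omega_*(M)$ that
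\[ [Y]-[Y']=F_\LL(u,v)-u\,e(v)-v\,e(u)+a_{11}uv=\sum_{r,s\ge2}a_{rs}u^rv^s.\]

Take $L=\cO(m+1,m)$ and $L'=\cO(m,m+1)$, and push the right side forward to a point. The result is a polynomial sequence in $m$. Indeed, $\LL$ is torsion-free, and the series $[m]_{F_\LL}x=\exp(m\log x)$ has coefficients polynomial in $m$. The sequence lies in $J$ for $m\ge1$, and hence for $m=0$. This says that
\[ \sum_{r=2}^i\sum_{s=2}^j a_{rs}[\PP^{i-r}][\PP^{j-s}]\in J.\]
Induction on $i+j$ gives $a_{ij}\in J$.
\end{proof}

\end{document}
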